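# Connectivity of hypergraph matching complexes

Claude

*Autonomous unpublished manuscript*

**Abstract.** Athanasiadis conjectured that his connectivity bound for the matching complex of the complete $r$-uniform hypergraph is sharp. We show that it is sharp if $r+1$ is a prime power, and that otherwise it can be improved by a linear function of the number of vertices.

**Contents.** 1. Introduction. 2. Two-row modules and their levels. 3. Connectivity at a fixed level. 4. Matching complexes.

## 1. Introduction

Let $r\ge 2$. A *matching* on a finite set $S$ is a collection of pairwise disjoint $r$-subsets of $S$, called its *edges*. The matchings are the faces of a simplicial complex $M_r(S)$. We write $M_r(n)$ when $S=[n]=\{1,\dots,n\}$, and set
$$\mu_r(n):=\left\lfloor \frac{n-r}{r+1}\right\rfloor .$$

**Connectivity.** The first connectivity bounds for $M_r(n)$ are due to Björner, Lovász, Vrećica and Živaljević [BLVZ94]. For $r\geq 3$ they were improved by Athanasiadis.

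**Theorem 1.1** ([BLVZ94] for $r=2$, [Ath04] in general). *For $n\ge r$, the complex $M_r(n)$ is $(\mu_r(n)-1)$-connected.*

Athanasiadis conjectured in [Ath04] that this bound is sharp. For $r=2$ sharpness is a theorem of Shareshian and Wachs [SW07], completing work of Bouc [Bou92]. We know of no other $r$ for which the conjecture has been decided.

**Koszul homology.** Let $\mathfrak m$ be the ideal of the variables in a polynomial ring. The reduced homology of $M_r(n)$ is the Koszul homology of $\mathfrak m^r$ in a squarefree multidegree of size $n$. In this language, Bruns, Conca and Römer [BCR11, Corollary 3.7] showed that $\widetilde H_{\mu_r(n)}(M_r(n))$ vanishes for $n=(r+1)i+r-1$ and $i\ge r$, over fields of characteristic zero or greater than $r+1$. The conjecture is therefore a question about torsion at small primes. Our main result answers it one prime at a time.

**Theorem A.** *Let $\mathbf k$ be a field and $r\geq 2$.*

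1. *If $r+1$ is a power of the characteristic of $\mathbf k$, then $\widetilde H_{\mu_r(n)}(M_r(n);\mathbf k)\neq0$ for every $n>r$.*
2. *If it is not, and $r\ge3$, then $\widetilde H_d(M_r(n);\mathbf k)=0$ whenever*
$$d\le \frac{2n}{2r+1}-5 .$$

The first of two consequences settles the conjecture for every $r$.

**Corollary B.** *Let $r\ge2$.*

1. *If $r+1$ is a prime power, then $M_r(n)$ is not $\mu_r(n)$-connected for any $n>r$.*
2. *Otherwise $M_r(n)$ is $\left(\lfloor \frac{2n}{2r+1}\rfloor-5\right)$-connected. In particular it is $\mu_r(n)$-connected for all $n\ge(2r+1)(4r+5)$.*

*Proof.* Part (1) is immediate. In (2) we have $r\geq5$, and Theorem A(2) applies to every field. So the reduced integral homology vanishes in degrees at most $c:=\lfloor \frac{2n}{2r+1}\rfloor-5$. If $c\ge1$, then $\mu_r(n)\ge2$, so the complex is simply connected by Theorem 1.1 and the Hurewicz theorem applies. Finally, $\frac{n-r}{r+1}\le\frac{2n}{2r+1}-5$ is equivalent to $n\ge(2r+1)(4r+5)$. ∎

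Thus the conjecture holds for $r=2,3,4,6,7,8,10,\dots$ and fails for $r=5,9,11,13,\dots$.

The $r$-th Veronese ring of a polynomial ring satisfies the property $N_r$ over every field [Gre84, BCR11]. It satisfies $N_{r+1}$ in characteristic zero or greater than $r+1$ [BCR11]. The second consequence shows that $N_r$ is the best possible statement for infinitely many $r$ in each positive characteristic.

**Corollary C.** *If $r\ge2$, $r+1$ is a power of the characteristic of $\mathbf k$, and $m\ge r(r+3)$, then the $r$-th Veronese ring of $\mathbf k[x_1,\dots,x_m]$ does not satisfy $N_{r+1}$.*

*Proof.* By [BCR11, Lemma 4.1], its Betti number $\beta_{r+1,r+3}$ is the dimension of the $(r+1)$-st Koszul homology of $\mathfrak m^r$ in degree $n=r(r+3)$. A squarefree multidegree contributes $\widetilde H_r(M_r(n);\mathbf k)$. Since $\mu_r(n)=r$, this is nonzero by Theorem A(1). ∎

**The method.** Our use of annihilators resembles an idea from the study of regularity of $\mathbf{FI}$-modules by Nagpal, Sam and Snowden [NSS18] and Bahran [Bah22]. They replace the number of rows of a symmetric group representation by an invariant defined through annihilator ideals, which makes sense in every characteristic. It rules out cancellation in the extremal degree, and in [Bah22] its behavior under restriction gives explicit ranges.

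Here, restriction to $\mathfrak S_3$ shows that a smallest counterexample to Theorem A(2) has at most two rows in a characteristic-free sense. Such modules are detected at some level $q$, a power of the characteristic. At level $q=r+1$ all terms of the chain complex but one are annihilated, so nothing can cancel. At every other level we prove a steeper vanishing line.

We do not treat the companion conjecture of [Ath04] on multiple chessboard complexes, and we leave the following open.

**Conjecture 1.2.** *If $2r+1$ is a power of the characteristic of $\mathbf k$, then the coefficient $\frac2{2r+1}$ in Theorem A(2) cannot be increased.*

## 2. Two-row modules and their levels

From now on $\mathbf k$ is algebraically closed of characteristic $p>0$, and $q=p^e$ with $e\ge1$. Modules are finite-dimensional. Complexes are graded homologically, and $[1]$ raises degrees by one.

Let $G=\mathrm{SL}_2$, with natural module $V$. We write $\nabla(a)=\operatorname{Sym}^aV$ and $\Delta(a)=\nabla(a)^*$. The simple and the indecomposable tilting module of highest weight $a$ are $L(a)$ and $T(a)$. All four coincide for $a=q-1$. Our reference for $G$-modules is [Jan03].

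**Theorem 2.1** ([BEO23], [Cou21]). *There are an abelian rigid symmetric tensor category $\operatorname{Ver}_q$ over $\mathbf k$ and a full $\mathbf k$-linear symmetric monoidal functor $F\colon\operatorname{Tilt}G\to\operatorname{Ver}_q$ such that:*

1. *$F(T(a))=0$ if and only if $a\ge q-1$.*
2. *$F(T(a))$ is projective for $q/p-1\le a\le q-2$.*

As in any tensor category, tensoring with a nonzero object of $\operatorname{Ver}_q$ is exact and faithful. Put $V_q:=F(V)$.

**Definition 2.2.** Let $n\ge3$, let $\alpha:=\sum_{\sigma\in\mathfrak S_3}\operatorname{sgn}(\sigma)\sigma$, and let $E$ be a $\mathbf k\mathfrak S_n$-module. We say that $E$ **has at most two rows** if $\alpha E=0$. We call $q$ a **level** of $E$ if
$$E_q:=E\otimes_{\mathbf k\mathfrak S_n}V_q^{\otimes n}\neq0 .$$
Here left and right modules are identified by inversion.

**Proposition 2.3.** *A nonzero module with at most two rows has a level.*

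*Proof.* The map $\mathbf k\mathfrak S_n\to R:=\operatorname{End}_G(V^{\otimes n})$ is surjective, and its kernel is the ideal generated by $\alpha$ [DP76]. So $E$ is a right $R$-module. Choose a simple quotient $D$ of $E$ and a primitive idempotent $\varepsilon\in R$ with $D\varepsilon\ne0$. Then $\varepsilon V^{\otimes n}\cong T(a)$ for some $a$.

Choose $q$ with $q/p-1\le a\le q-2$, so that $P:=F(T(a))$ is a nonzero projective summand of $V_q^{\otimes n}$. Then
$$\operatorname{Hom}(P,E_q)=E\otimes_R\operatorname{Hom}(P,V_q^{\otimes n}).$$
As $F$ is full, $\operatorname{Hom}(P,V_q^{\otimes n})$ is a nonzero quotient of $\operatorname{Hom}_G(T(a),V^{\otimes n})=R\varepsilon$. It therefore surjects onto the simple top $L$ of $R\varepsilon$. Since $D\otimes_RL\neq0$, we get $E_q\ne0$. ∎

**Remark 2.4.** In characteristic zero, $\alpha E=0$ says that all Specht constituents of $E$ have at most two rows. For $q=3$, the element $1+(1\,2)$ annihilates $V_3^{\otimes 2}$, as we shall see in Lemma 4.2. This element generates the good ideal used in [NSS18, Bah22] when $2$ is invertible. In Proposition 4.1, the vanishing of $\operatorname{Sym}^{q-1}V_q$ takes the place of this relation.

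**The functors $\Phi$ and $\Theta$.** The natural functor $K^b(\operatorname{Tilt}G)\to D^b(G)$ is a symmetric monoidal equivalence. Hence $F$ extends to a symmetric monoidal triangulated functor
$$\Phi\colon D^b(G)\to D^b(\operatorname{Ver}_q).$$
See [New26] for related uses of $G$-modules to describe $\operatorname{Ver}_q$.

Choose a Borel subgroup $B$ and label its characters $\mathbf k_a$ so that $\operatorname{Ind}_B^G\mathbf k_a=\nabla(a)$ for $a\ge0$. Then $V$ has a weight basis $x,y$ in which $x$ spans a $B$-submodule $\mathbf k_{-1}$. For $a\geq1$, multiplication by $x$ gives an exact sequence
$$0\to\nabla(a-1)\otimes\mathbf k_{-1}\to\nabla(a)\to\mathbf k_a\to0. \tag{2.1}$$
Set
$$\Theta:=\Phi\circ \mathrm R\!\operatorname{Ind}_B^G\colon D^b(B)\to D^b(\operatorname{Ver}_q).$$
For a bounded complex $Z$ of $G$-modules, the tensor identity gives $\Theta(Z\otimes N)\cong\Phi(Z)\otimes\Theta(N)$. In particular $\Theta(Z)=\Phi(Z)$, and $\Theta$ kills everything of the form $\nabla(q-1)\otimes N$.

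**Proposition 2.5.** *The following hold.*

1. *If $Z$ is a $G$-module with all weights at most $q-1$, then $\Phi(Z)$ is concentrated in degree $0$. Hence $\Phi$ is exact on such modules.*
2. *The object $\omega:=\Phi(\nabla(q-2))$ is nonzero, and $\Theta(\mathbf k_a)$ is concentrated in degree $\lfloor a/q\rfloor$ for every $a\in\mathbb Z$.*
3. *For $a\ge0$, the functor $\Phi$ takes the multiplication $\nabla(q)\otimes\nabla(a)\to\nabla(q+a)$ to an isomorphism.*

*Proof.* (1): We first recall why $L(q/p-1)\otimes L(a)$ is tilting for $a\le q-1$. This is clear for $e=1$. For $e>1$, write $a=a_0+pa_1$ with $0\le a_0<p$. By Steinberg's theorem the module is
$$\big(L(p-1)\otimes L(a_0)\big)\otimes\big(L(q/p^2-1)\otimes L(a_1)\big)^{(1)} ,$$
where the superscript is the Frobenius twist. The first factor is a sum of modules $T(b)$ with $p-1\le b\le2p-2$. The second is the twist of a tilting module by induction. The product is then tilting by Donkin's tensor product theorem.

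Extensions of tilting modules split, so $T(q/p-1)\otimes Z$ is tilting. Thus $F(T(q/p-1))\otimes\Phi(Z)$ lies in degree $0$, and its first factor is nonzero.

(2): Take (2.1) for $\nabla(q-1)$ and twist it by $\mathbf k_{a+1}$. This gives
$$\Theta(\mathbf k_{a+q})\cong\omega\otimes\Theta(\mathbf k_a)[1].$$
The case $a=-q$ shows that $\omega\neq0$. The same formula reduces the second claim to $0\le a\le q-1$, where it follows from (1).

(3): The multiplication is obtained by applying $\mathrm R\!\operatorname{Ind}_B^G$ to the surjection $\nabla(q)\otimes\mathbf k_a\to\mathbf k_{q+a}$. Its kernel $\nabla(q-1)\otimes\mathbf k_{a-1}$ is killed by $\Theta$. ∎

## 3. Connectivity at a fixed level

We fix $q$ in this section. A complex of $B$-modules is **admissible** if it is bounded below and only finitely many distinct weights occur in it.

By Proposition 2.5(2), $\Theta$ takes a module with weights at least $\lambda$ to a complex in degrees at least $\lfloor\lambda/q\rfloor$. So for admissible $N$, with brutal truncations $N_{\le D}$, the object
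$$h_d(N):=H_d\,\Theta(N_{\le D})\qquad(D\gg0)$$
does not depend on $D$. For the same reason, the functors $h_d$ invert quasi-isomorphisms and take short exact sequences to long exact sequences.

**Definition 3.1.** For admissible $N$ and $s\in\mathbb R$, we write $N\succeq s$ if
$$h_d(N\otimes\mathbf k_a)=0\quad\text{for all integers $a,d$ with }\ d\le s+\tfrac aq-1 .$$

Proposition 2.5(2) gives $\mathbf k_0\succeq0$.

**Proposition 3.2.** *Let $N,N'$ be admissible.*

1. *If $N$ has a finite filtration whose sections are all $\succeq s$, then $N\succeq s$.*
2. *Suppose that $N\succeq s$, and that $t+\lambda/q\ge s'$ for every $t$ and every weight $\lambda$ of $H_t(N')$. Then $N\otimes N'\succeq s+s'$.*
3. *Suppose that $N\succeq s$, that $N'$ lies in degrees at least $t$, and that each term of $N'$ is a $G$-module whose image under $\Phi$ lies in degree $0$. Then $N\otimes N'\succeq s+t$.*

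*Proof.* Part (1) follows from the long exact sequence. In (2) and (3), the part of $N'$ in large degrees does not affect a given $h_d(N\otimes N'\otimes\mathbf k_a)$, so we may take $N'$ bounded.

For (2), filter $N'$ by its homology modules, and these by characters. By definition $N\otimes\mathbf k_\lambda[t]\succeq s+t+\lambda/q$. For (3), filter $N'$ by its terms and use the tensor identity. ∎

The next lemma has the usual shape of a homological stability argument; compare the vanishing lines in [GKR18].

**Lemma 3.3.** *Let $c\ge1$, and let $f$ be a weakly increasing function. Let $A_m\succeq0$ be admissible complexes for $m\ge0$, with maps $A_{m-1}\otimes\mathbf k_{-c}\to A_m$ whose cones are $\succeq f(m)$. Then $A_m\succeq f(m)-1$.*

*Proof.* Let $d\le f(m)+a/q-2$. For every $t\ge1$, the cone of
$$A_{m+t-1}\otimes\mathbf k_{a+(t-1)c}\to A_{m+t}\otimes\mathbf k_{a+tc}$$
has $h_{d+1}=0$, so this map is injective on $h_d$. Thus $h_d(A_m\otimes\mathbf k_a)$ embeds in $h_d(A_{m+t}\otimes\mathbf k_{a+tc})$. The latter vanishes for $t\gg0$, because $A_{m+t}\succeq0$. ∎

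**Group homology.** For a finite group $\Gamma$ acting on a complex $A$, let $C(\Gamma;A)$ be the total bar complex computing $H_*(\Gamma;A)$. Using Koszul signs, put
$$P_m(A):=C(\mathfrak S_m;A^{\otimes m}).$$
Suppose $A'\subseteq A$ is a subcomplex, and filter $A^{\otimes m}$ by the number $u$ of factors in $A'$. By Shapiro's lemma and the Künneth formula, the resulting sections of $P_m(A)$ are quasi-isomorphic to
$$P_u(A')\otimes P_{m-u}(A/A'). \tag{3.1}$$

Let $R_u$ be the cone of $C(\mathfrak S_{u-1};\mathbf k)\to C(\mathfrak S_u;\mathbf k)$, with $R_0=\mathbf k$. Nakaoka [Nak60] proved that $H_t(\mathfrak S_{u-1};\mathbf k)\to H_t(\mathfrak S_u;\mathbf k)$ is always injective, and bijective for $u>2t$. Hence
$$H_t(R_u)=0\quad\text{for } t<u/2. \tag{3.2}$$

**Proposition 3.4.** *If $1\le c\le q/2-1$, then $P_m(\Delta(c))\succeq m/q-1$.*

*Proof.* Propositions 2.5(1) and 3.2(3) give $P_m(\Delta(b))\succeq0$ for $0\le b\le q-1$. The dual of (2.1) is
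$$0\to\mathbf k_{-c}\to\Delta(c)\to\Delta(c-1)\otimes\mathbf k_1\to0 .$$
Appending a tensor factor in $\mathbf k_{-c}$ defines a map $P_{m-1}(\Delta(c))\otimes\mathbf k_{-c}\to P_m(\Delta(c))$. It raises the index $u$ in (3.1) by one, and on sections it is induced by $\mathfrak S_{u-1}\subset\mathfrak S_u$. So its cone is filtered with sections
$$R_u\otimes\mathbf k_{m-(c+1)u}\otimes P_{m-u}(\Delta(c-1)),\qquad 0\le u\le m .$$
By (3.2) and Proposition 3.2(2), each section is $\succeq \frac u2+\frac{m-(c+1)u}q\ge\frac mq$. Now apply Lemma 3.3. ∎

**Remark 3.5.** In degree zero, Proposition 3.4 says that high symmetric powers of $\Phi(\Delta(c))$ vanish. This is an instance of the maximal nilpotence of $\operatorname{Ver}_q$, proved in [CEO24] for $p=2$ and in [CFNO26] in general. We need the explicit range in all degrees.

From now on we write $\beta:=r+\frac12$.

**Corollary 3.6.** *Let $q\ge r+2$ and $X:=\nabla(r-1)\otimes\mathbf k_{-1}$. Then $P_j(X[1])\succeq jr/\beta-1$.*

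*Proof.* If $q\ge2r+1$, Proposition 3.2 gives $P_j(X[1])\succeq j-j/q\ge jr/\beta$.

Otherwise $c:=q-1-r$ satisfies $1\le c\le q/2-1$. Multiplication by powers of $x$ embeds both $\nabla(r-1)\otimes\mathbf k_{-c-1}$ and $\nabla(c)\otimes\mathbf k_{-r}$ in $\nabla(q-1)$. Since $\nabla(q-1)$ is self-dual, the cokernel of the first embedding is dual to the second submodule. Twisting by $\mathbf k_c$, we obtain an exact sequence
$$0\to X\to\nabla(q-1)\otimes\mathbf k_c\to\Delta(c)\otimes\mathbf k_{q-1}\to0 .$$

Let $Y$ be the complex formed by its first two terms, in degrees $1$ and $0$. The terms of the kernel of $P_j(Y)\to P_j(X[1])$ are sums of modules with a tensor factor $\nabla(q-1)$. So this map is an isomorphism on every $h_d$, after any twist.

On the other hand, $P_j(Y)$ is quasi-isomorphic to $P_j(\Delta(c))\otimes\mathbf k_{j(q-1)}$. By Proposition 3.4, this is $\succeq \frac jq-1+\frac{j(q-1)}q=j-1$. ∎

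## 4. Matching complexes

**The chain complex and its shift.** Let $K_S$ be the augmented oriented chain complex of $M_r(S)$ over $\mathbf k$, graded by the number of edges. Thus
$$H_i(K_S)=\widetilde H_{i-1}(M_r(S);\mathbf k).$$
We write $K_n$ for $K_{[n]}$ and $[A]$ for the chain given by an edge $A$. Chains on disjoint sets are multiplied by the join.

The complexes $K_S$ form a complex of $\mathbf{FI}$-modules. Comparing it with its shift gives the exact sequence
$$0\to K_{n-1}\to K_n\to\bigoplus_{A\ni n}K_{[n]\setminus A}[1]\to0, \tag{4.1}$$
where $A$ runs over edges. The connecting map is induced by the inclusions $[n]\setminus A\subseteq[n-1]$. Sequences of this kind go back to [Bou92].

### 4.1. Non-vanishing

For a set $S$ of size $r+1$ with two chosen elements $a\ne b$, the chain $[S\setminus a]-[S\setminus b]$ is a cycle. We call it an *elementary cycle* on $S$. Products of elementary cycles also appear in [Bou92, SW07, BCR11].

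**Proposition 4.1.** *Suppose $r+1=q$. Let $i\ge1$ and $qi\le n\le qi+r-1$. Then a product $\xi$ of $i$ elementary cycles on disjoint subsets of $[n]$ is not a boundary in $K_n$.*

*Proof.* It suffices to treat $n=qi+r-1$. Let $O_n$ be the augmented *ordered* chain complex. It has a basis of sequences of edges, any two of which are equal or disjoint. The natural map $O_n\to K_n$ is a quasi-isomorphism. Concatenation lifts $\xi$ to a cycle $\tilde\xi$ of $O_n$, and we must show that $\tilde\xi$ is not a boundary.

Let $O$ be the part of $O_n\otimes_{\mathbf k\mathfrak S_n}V^{\otimes n}$ in degrees at most $i+1$. Its term of degree $0$ is $\nabla(n)$. The stabilizer of a nonempty sequence of edges is a Young subgroup $\mathfrak S_r^{\,t}\times\mathfrak S_{n-tr}$ with $t\ge1$. So every other term is a sum of modules $\nabla(r)^{\otimes t}\otimes\nabla(n-tr)$ with $t\geq1$. These are killed by $\Phi$, because $r=q-1$.

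Let $W$ be the multiplication map $\nabla(r)\otimes V\to\nabla(q)$, placed in degrees $1$ and $0$. This is the part of $O_q\otimes_{\mathbf k\mathfrak S_q}V^{\otimes q}$ in degrees at most $1$. Concatenating over the $i$ chosen subsets, and leaving the other $r-1$ elements unmatched, gives a chain map
$$\phi\colon W^{\otimes i}\otimes\nabla(r-1)\to O .$$
The terms of positive degree in the source are also killed by $\Phi$. In degree $0$, the map $\phi$ is the multiplication $\nabla(q)^{\otimes i}\otimes\nabla(r-1)\to\nabla(n)$. By Proposition 2.5(3), $\Phi(\phi)$ is an isomorphism.

The only homology of $W$ is $H_1(W)\cong\nabla(r-1)\otimes\Lambda^2V\cong\nabla(r-1)$. So the source of $\phi$ is quasi-isomorphic to its module of $i$-cycles, which is $\nabla(r-1)^{\otimes(i+1)}$.

The chain map $V^{\otimes n}[i]\to O$, $v\mapsto\tilde\xi\otimes v$, is the composite of $\phi$ with a map into these cycles,
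$$\psi\colon V^{\otimes n}\to\nabla(r-1)^{\otimes(i+1)} .$$
Up to sign and reordering, $\psi$ is the tensor product of $i+1$ multiplication maps $V^{\otimes(r-1)}\to\nabla(r-1)$ and $i$ projections $V^{\otimes2}\to\Lambda^2V$. By Proposition 2.5(1), $\Phi$ takes each factor to an epimorphism. Hence $\Phi(\psi)$ is an epimorphism onto $\omega^{\otimes(i+1)}\ne0$.

It follows that $v\mapsto\tilde\xi\otimes v$ is nonzero in $D^b(G)$. If $\tilde\xi$ were the boundary of a chain $\eta$, then $v\mapsto\eta\otimes v$ would be a null-homotopy of this map. ∎

### 4.2. Explicit bounds away from level $r+1$

We now study the admissible complexes
$$N_n:=C(\mathfrak S_n;K_n\otimes V^{\otimes n}).$$
Their terms are sums of copies of $V^{\otimes n}$. Therefore $N_n\succeq0$, and
$$h_d(N_n)=H_d(\mathfrak S_n;K_n\otimes V_q^{\otimes n}). \tag{4.2}$$

**Lemma 4.2.** *For every $q$ we have $P_u(V)\succeq u/q-1$.*

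*Proof.* For $q\ge4$ this is Proposition 3.4 with $c=1$. For $q=2$ it is trivial, since $V_2=0$.

Let $q=3$, and let $\tau$ be the symmetry of $V_3^{\otimes2}$. By Proposition 2.5(1), the cokernel of $1-\tau$ is $\Phi(\nabla(2))=0$. As $(1+\tau)(1-\tau)=0$, we get $\tau=-1$. So $\mathfrak S_u$ acts on $V_3^{\otimes u}$ by the sign, and it suffices to show that $H_d(\mathfrak S_u;\operatorname{sgn})=0$ for $d\le(u-2)/3$.

Let $K'$ be the complex $K_u$ for $r=2$. For $j\ge1$, the module $K'_j\otimes\operatorname{sgn}$ is induced from a character of the stabilizer of a matching. This character is nontrivial on the normal subgroup $\mathfrak S_2^{\,j}$, whose order is prime to $3$. So the module has no group homology, and
$$H_d(\mathfrak S_u;\operatorname{sgn})=H_d(\mathfrak S_u;K'\otimes\operatorname{sgn}).$$
The right side vanishes for $d\le(u-2)/3$ by Theorem 1.1. ∎

**Lemma 4.3.** *We have $H_t(\mathfrak S_v;K_v)=0$ for $t\le v/r-1$.*

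*Proof.* Filter the cone of $C(\mathfrak S_{w-1};K_{w-1})\to C(\mathfrak S_w;K_w)$ by the number $j$ of edges. The sections are quasi-isomorphic to
$$R_u\otimes C(\mathfrak S_r\wr\mathfrak S_j;\mathbf k[1]^{\otimes j}),\qquad u+jr=w .$$
By (3.2), their homology lies in degrees at least $u/2+j\ge w/r$.

So for $t\le v/r-1$, the map $H_t(\mathfrak S_v;K_v)\to H_t(\mathfrak S_{v+r};K_{v+r})$ is injective. It is also zero. Indeed, the join with the edge $\{v+1,\dots,v+r\}$ is an $\mathfrak S_v$-equivariant null-homotopy of $K_v\to K_{v+r}$. ∎

**Theorem 4.4.** *If $r\ge3$ and $q\ne r+1$, then $N_n\succeq n/\beta-3$. In particular $h_d(N_n)=0$ for $d\le n/\beta-4$.*

*Proof.* Suppose first that $q\le r$. Filtering by the number $j$ of edges gives sections quasi-isomorphic to
$$C\big(\mathfrak S_r\wr\mathfrak S_j;(V^{\otimes r}[1])^{\otimes j}\big)\otimes P_u(V),\qquad u+jr=n .$$
By Lemma 4.2 and Proposition 3.2(3), each is $\succeq j+u/q-1\ge n/r-1$. This suffices.

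Now suppose that $q\ge r+2$. A basis element of $K_n\otimes V^{\otimes n}$ is an oriented matching together with a coloring of $[n]$ by $x$ and $y$. Call an edge *marked* if it contains an element colored $x$. Let $u$ be the number of unmatched elements colored $x$, and let $j$ be the number of marked edges.

The action of $B$ can only change colors from $y$ to $x$, so it does not decrease $u$ or $j$. Deleting an unmarked edge preserves $u$ and $j$. Deleting a marked edge strictly increases $2u+j$. Thus $2u+j$ defines a finite decreasing filtration by $(B\times\mathfrak S_n)$-stable subcomplexes.

Let $V_+\subset V^{\otimes r}$ be the kernel of $V^{\otimes r}\to\mathbf k_r$, which is spanned by the colorings that use $x$. The associated graded complex is
$$\bigoplus_{u+jr+v=n}\operatorname{Ind}_{\mathfrak S_u\times(\mathfrak S_r\wr\mathfrak S_j)\times\mathfrak S_v}^{\mathfrak S_n}\Big(\mathbf k_{-u}\otimes(V_+[1])^{\otimes j}\otimes K_v\otimes\mathbf k_v\Big).$$

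Adding the element $n$, unmatched and colored $x$, defines a map $N_{n-1}\otimes\mathbf k_{-1}\to N_n$. It raises $u$ by one and preserves $j$ and $v$. Put $U:=C(\mathfrak S_r;V_+)$. By Shapiro's lemma and the Künneth formula, the cone of this map has a finite filtration with sections quasi-isomorphic to
$$\big(R_u\otimes\mathbf k_{-u}\big)\otimes P_j(U[1])\otimes\big(C(\mathfrak S_v;K_v)\otimes\mathbf k_v\big),\qquad u+jr+v=n. \tag{4.3}$$
We estimate the three factors.

- A weight $\lambda$ in degree $t$ of the homology of the first factor satisfies $t+\lambda/q\ge u(\frac12-\frac1q)$, by (3.2). Since $q\ge5$ and $r\ge3$, this is at least $\frac{3u}{10}\geq\frac{2u}7\ge u/\beta$.

- For the third factor, Lemma 4.3 gives $t+\lambda/q\ge v/r-1\ge v/\beta-1$.

- For the second factor, note that $H_0(U)=x\cdot\nabla(r-1)\cong X$. The canonical truncation $U':=\tau_{\ge1}U$ lies in degrees at least $1$ and has weights at least $-r$, and $U/U'$ is quasi-isomorphic to $X$. By (3.1), $P_j(U[1])$ is filtered with sections $P_l(U'[1])\otimes P_{j-l}(X[1])$. Here $P_l(U'[1])$ lies in degrees at least $2l$ and has weights at least $-rl$, and $2l-rl/q\ge l$. Corollary 3.6 and Proposition 3.2 now give $P_j(U[1])\succeq jr/\beta-1$.

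By Proposition 3.2(2), every complex (4.3) is $\succeq n/\beta-2$. Lemma 3.3 completes the proof. ∎

### 4.3. Reduction to two rows

**Proposition 4.5.** *Let $n\ge3$. If $H_{i-2}(K_{n-2r-1})=0$ and $H_{i-3}(K_{n-3r})=0$, then $H_i(K_n)$ has at most two rows. Here $K_m=0$ for $m<0$.*

*Proof.* The action of $\alpha$ on $K_n$ factors through the subcomplex $\alpha K_n$. It therefore suffices to show that $H_i(\alpha K_n)=0$.

If two of the elements $1,2,3$ lie in the same edge of a matching, or are both unmatched, then their transposition fixes the oriented matching. Hence $\alpha$ kills it. In every other matching, either two or three edges meet $\{1,2,3\}$, each in one element. As $r\ge2$, the group $\mathfrak S_3$ acts freely on the possible sets of such edges. So the elements $\alpha m$, with $m$ running over orbit representatives of these matchings, form a basis of $\alpha K_n$.

The basis elements with two edges meeting $\{1,2,3\}$ span a subcomplex. Deleting one of those two edges gives a matching killed by $\alpha$, so this subcomplex is a direct sum of copies of $K_{n-2r-1}[2]$. The quotient is a direct sum of copies of $K_{n-3r}[3]$. Both have $H_i=0$ by hypothesis. ∎

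***Proof of Theorem A.*** Extending the field changes neither assertion. Vanishing in positive characteristic implies vanishing in characteristic zero, and there is always a prime of which $r+1$ is not a power. So we may assume that $\mathbf k$ is algebraically closed of characteristic $p>0$.

(1): Let $q=r+1$, and write $n=qi+s$ with $-1\le s\le r-1$. Then $\mu_r(n)=i-1$, and we must show that $H_i(K_n)\ne0$. For $s\ge0$ this is Proposition 4.1.

Let $s=-1$, so that $i\ge2$ because $n>r$. Partition $[n-1]$ into two sets $A,A'$ of size $r-1$, two elements $a,b$, and $i-2$ sets of size $q$. Let $w$ be a product of elementary cycles on the last $i-2$ sets, and put
$$z:=\big([A\cup a]-[A\cup b]\big)\,w,\qquad z':=\big([A'\cup a]-[A'\cup b]\big)\,w .$$
By Proposition 4.1, these are nonzero in $H_{i-1}(K_{[n-1]\setminus A'})$ and $H_{i-1}(K_{[n-1]\setminus A})$ respectively. These groups are distinct summands in the source of the connecting map of (4.1).

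However, $A\cup a$ is disjoint from $A'\cup b$, and $A'\cup a$ is disjoint from $A\cup b$. Hence $z+z'$ is a boundary in $K_{n-1}$; this relation is also used in the proof of [BCR11, Theorem 3.6]. So the connecting map is not injective, and $H_i(K_n)\neq0$.

(2): We must show that $H_i(K_n)=0$ whenever $i\le n/\beta-4$. Suppose not, and choose a counterexample $E:=H_i(K_n)$ with first $n$, and then $i$, as small as possible. Then $n\geq4\beta>3$. Since $2r+1=2\beta$ and $3r\le3\beta$, we have
$$i-2\le\frac{n-2r-1}\beta-4,\qquad i-3\le\frac{n-3r}\beta-4 .$$
By the minimality of $n$ and Proposition 4.5, $E$ has at most two rows. By Proposition 2.3 it has a level $q$, and $q\ne r+1$ because $q$ is a power of $p$.

By the minimality of $i$, the module $E$ is the lowest nonzero homology of $K_n$. So (4.2) gives
$$h_i(N_n)=H_i(\mathfrak S_n;K_n\otimes V_q^{\otimes n})=E_q\ne0,$$
which contradicts Theorem 4.4. ∎
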